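\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\newcommand{\ent}{\mathrm{h}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title[Borel systems in homogeneous spaces]{Isomorphism and embedding of Borel systems in homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hochman proved that a mixing shift of finite type contains, up to a null set, every free Borel system of smaller entropy. We prove this, with no exceptional set, for every mixing affine map of a finite volume homogeneous space $G/\Gamma$ whose derivative is diagonalizable in the central direction. The group $G$ may be any connected Lie group, and $G/\Gamma$ need not be compact. The same conclusion holds for all ergodic automorphisms of compact nilmanifolds. In general these systems contain no shift of finite type.

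It follows that, off their periodic points, diagonal translations of irreducible semisimple quotients and ergodic automorphisms of nilmanifolds are determined up to Borel isomorphism by their entropy, and are isomorphic to the mixing positive recurrent Markov shifts of that entropy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Krieger's theorem realizes each aperiodic ergodic system of small enough entropy inside a given mixing shift of finite type (SFT). Hochman \cite{Ho13} showed that one Borel embedding can serve all invariant measures of a system at once. He deduced that entropy classifies many hyperbolic and symbolic systems, after discarding the periodic points and a set which is null for every invariant measure.

This theorem has been improved in two directions. First, the null set can be dispensed with. Boyle, Buzzi and G\'omez \cite{BBG} showed this for isomorphisms of strongly positive recurrent Markov shifts, and Hochman \cite{Ho19} for all targets containing mixing SFTs of nearly full entropy. Second, the target need not contain an SFT. Following work of Quas and Soo \cite{QS}, Burguet \cite{Bu} and Chandgotia and Meyerovitch \cite{CM} proved universality for compact systems with almost weak specification. This property holds for ergodic toral automorphisms \cite{Ma} and other compact homogeneous systems \cite{GSW}.

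The embeddings of the second kind are limits which converge by the Borel--Cantelli lemma, so a null set is lost. Whether this can be avoided, even for toral automorphisms, is asked in \cite[Section 5.4]{Open}. In this paper we obtain both improvements at once for affine maps of homogeneous spaces.

\subsection{Borel systems and universality}

A \emph{Borel system} $(Z,T)$ is a Borel automorphism of a standard Borel space. Its \emph{free part} is the set of non-periodic points, and it is \emph{free} if this is all of $Z$. Its entropy $\ent(Z)$ is the supremum of the entropies of its invariant probability measures. An \emph{embedding} is an injective equivariant Borel map, defined at every point. A Borel set is \emph{full} if every invariant probability measure gives it mass one.

Following \cite{Ho13}, a system $X$ is \emph{$t$-universal} if every free system of entropy less than $t$ has an invariant full subset which embeds in $X$. We shall prove a stronger property.

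\begin{defn}
A Borel system $X$ of positive entropy is \emph{exactly universal} if every free Borel system, all of whose ergodic invariant probability measures have entropy less than $\ent(X)$, embeds in $X$.
\end{defn}

\subsection{Main results}

Let $G$ be a non-trivial connected Lie group, $\Gamma$ a lattice, and $X=G/\Gamma$. An \emph{affine map} of $X$ has the form $f(g\Gamma)=a\Psi(g)\Gamma$, where $a\in G$ and $\Psi$ is an automorphism of $G$ with $\Psi(\Gamma)=\Gamma$. Thus
\[
f(gx)=\Phi(g)f(x),\qquad\text{where }\Phi(g)=a\Psi(g)a^{-1}.
\]
We also write $\Phi$ for the induced map of the Lie algebra. We say that $f$ has \emph{bounded center} if the eigenvalues of $\Phi$ of modulus one have no non-trivial Jordan blocks. Mixing and ergodicity refer to Haar measure.

\begin{thm}\label{thm:main}
Every mixing affine map of $X=G/\Gamma$ with bounded center is exactly universal. A free system of entropy less than $\ent(X)$ can be embedded with relatively compact image.
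\end{thm}

For non-compact $X$ we are not aware of an earlier proof even of $\ent(X)$-universality. Mixing cannot be weakened to ergodicity, as one sees by taking a product with an irrational rotation. For automorphisms of nilmanifolds the condition on the center is not needed.

\begin{thm}\label{thm:nil}
Every ergodic automorphism of a compact nilmanifold is exactly universal.
\end{thm}

The classification theorems of \cite{Ho13,Ho19} now extend as follows.

\begin{thm}\label{thm:iso}
If two systems from the following classes have the same finite positive entropy, then their free parts are Borel isomorphic:
\begin{itemize}
\item Translations of $G/\Gamma$ by $\exp\xi$, where $G$ is a connected semisimple linear group without compact factors, $\Gamma$ is an irreducible lattice, and $\operatorname{ad}\xi$ is non-zero and diagonalizable over $\mathbb R$,
\item Ergodic automorphisms of compact nilmanifolds,
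\item Mixing SFTs, mixing sofic shifts, and mixing positive recurrent Markov shifts.
\end{itemize}
\end{thm}

For example, translation by $\operatorname{diag}(2,1,\frac12)$ on $SL_3(\mathbb R)/SL_3(\mathbb Z)$ has entropy $\log16$. It has no periodic points, because $2^{-n}$ is not an algebraic integer. So it contains no SFT, and yet the whole system is Borel isomorphic to the set of non-periodic sequences on $16$ symbols.

These results rest on an equivariant form of specification. The metric $d$ is defined in Section \ref{sec:affine}.

\begin{thm}\label{thm:spec}
Let $f$ be as in Theorem \ref{thm:main}, let $Q\subseteq X$ be compact and let $\tau>0$. There is an $M$ with the following property. Let $(Z,T)$ be a free Borel system and $B\subseteq Z$ a Borel set. Suppose that the orbits alternate between runs in $B$ and runs outside $B$, that all runs have uniformly bounded length, and that the runs outside $B$ have length at least $M$. Let $p:B\to X$ be a Borel map sending each run to an orbit segment of $f$ which begins and ends in $Q$. Then there is an equivariant Borel map $\varphi:Z\to X$ with $d(\varphi(z),p(z))<\tau$ for all $z\in B$.
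\end{thm}

Here is the idea of the proof. A pseudo-orbit drifts in the central direction, and the drift can be corrected only by making large detours. Finer and finer corrections are needed. If each is placed without regard to the earlier ones, some points may be moved a large distance infinitely often. We therefore set aside in advance a supply of detours, organized in finite \emph{kits}. At each stage we spend part of the supply, and from the rest we assemble kits which correct drift on half the scale.

The main point is that the finer kits exist. For the commutator subgroup of the central group we use the idea of the Solovay--Kitaev algorithm \cite{DN}. For its abelianization we use the small interaction between two distant detours. This resembles the use of cross ratios to prove that length spectra are not arithmetic, as in \cite{Be}.

\subsection{An open problem}

Except for automorphisms of nilmanifolds, we have not been able to remove the assumption of bounded center. With Jordan blocks the drift grows polynomially between corrections, and one would need quantitative bounds where we use compactness.

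\begin{problem}
Is every affine map of $G/\Gamma$ with completely positive entropy exactly universal?
\end{problem}

Section \ref{sec:affine} collects elementary facts about affine maps. In Section \ref{sec:universality} we derive Theorems \ref{thm:main}--\ref{thm:iso} from Theorem \ref{thm:spec}, which is proved in Sections \ref{sec:kits} and \ref{sec:shadowing}.

\section{Affine maps}\label{sec:affine}

Unless stated otherwise, $f$ is mixing and has bounded center. Passing to the universal cover, we assume that $G$ is simply connected.

Let $\fg_w$ be the largest $\Phi$-invariant subspace of the Lie algebra $\fg$ on which all eigenvalues have modulus $e^w$. Then $[\fg_w,\fg_{w'}]\subseteq\fg_{w+w'}$. Put
\[
\fs=\bigoplus_{w<0}\fg_w,\qquad\fh=\fg_0,\qquad\fu=\bigoplus_{w>0}\fg_w,
\]
and let $S,H,U$ be the corresponding connected subgroups, each with its own Lie topology. The group $H$ normalizes $S$ and $U$. The exponential maps of $S$ and $U$ are diffeomorphisms, since these groups have contracting automorphisms. The product map $S\times H\times U\to G$ is a local diffeomorphism at every point. The letters $s$ and $u$ will denote elements of $S$ and $U$, and $h,k$ elements of $H$.

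Choose an inner product making $\fs,\fh,\fu$ orthogonal, such that $\Phi|_{\fh}$ is an isometry and $\Phi|_{\fs}$, $\Phi^{-1}|_{\fu}$ have norm at most $\lambda<1$. Since $f$ preserves volume and is not an isometry, $\fs$ and $\fu$ are non-zero. The inner product defines right-invariant metrics on $G,S,H,U$ and a complete Riemannian metric on $X$, all denoted by $d$. The map $f$ is bi-Lipschitz. The \emph{size} $|g|$ of an element is its distance from the identity, measured in $S$, $H$ or $U$ for elements of those groups. Thus
\[
d(gx,x)\le|g|,\qquad|\Phi s|\le\lambda|s|,\qquad|\Phi h|=|h|,\qquad|\Phi^{-1}u|\le\lambda|u|.
\]
Implicit constants in $O(\cdot)$, and the meaning of ``small'', depend only on $G$, $\Phi$ and the inner product. A small $g$ acts on the left as a $2$-Lipschitz map. It can be written as $g=uhs$, or with the factors in any other order, where the factors depend analytically on $g$ and have size at most $2|g|$.

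The next two lemmas are standard.

\begin{lem}\label{lem:unstable}
Let $(y_j)$ be a finite sequence in $X$ with $y_{j+1}=u_{j+1}f(y_j)$. Then there is an orbit segment $(v_jy_j)$ with $v_j\in U$ and $|v_j|\le\sum_{i>j}\lambda^{i-j}|u_i|$.
\end{lem}

\begin{proof}
Let the last $v_j$ be the identity, and put $v_j=\Phi^{-1}(v_{j+1}u_{j+1})$.
\end{proof}

\begin{lem}\label{lem:connect}
For every compact $Q\subseteq X$ and $\tau>0$ there is an $M$ such that:
\begin{enumerate}
\item If $x,y\in Q$ and $n\ge M$, then $f^n(ux)=hsy$ for some $u,h,s$ of size less than $\tau$.
\item Given finitely many orbit segments which begin and end in $Q$, indexed by intervals at distance at least $M$ from each other, there is an orbit which stays within $\tau$ of each segment on its interval.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tau'$ be much smaller than $\tau$. By mixing and compactness, for all large $n$ and all $x,y\in Q$ there are $g,g'$ of size less than $\tau'$ with $f^n(gx)=g'y$. Write $g=h_1s_1u_1$. Then
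\[
f^n(u_1x)=\Phi^n(h_1s_1)^{-1}g'y=u_2hsy
\]
with $u_2,h,s$ of size $O(\tau')$. Taking $u=\Phi^{-n}(u_2)^{-1}u_1$ proves (1).

For (2), apply (1) with $\tau'$ and the closed $1$-neighborhood of $Q$. At the end of each segment, jump along $U$ to a point whose orbit reaches $hsy$, where $y$ is the start of the next segment. This orbit stays within $2\tau'$ of that segment. Finally, remove the jumps by Lemma \ref{lem:unstable}.
\end{proof}

By (2), some power of $f$ has a compact invariant set which factors onto the full $2$-shift. Hence $\ent(X)>0$.

Let $(Z,T)$ be a free Borel system. For every $N$ its orbits can be cut in a Borel way into intervals with lengths between $N$ and $2N$; see \cite[Section 3]{Ho19}. When working on one orbit we identify it with $\mathbb Z$, and write $q_j$ for $q(T^jz)$. The \emph{jumps} of a map $q:Z\to X$ are the numbers $d(f(q(z)),q(Tz))$.

\begin{lem}\label{lem:glue}
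Suppose that the orbits of $Z$ are cut into intervals $[t,t']$ with $t'-t\ge N$, consecutive intervals sharing an endpoint, and that an orbit segment $(y_j)_{t\le j\le t'}$ is given on each, all in a Borel way. Suppose that at each cut the two adjacent segments are at distance less than $\tau$, where $\tau$ is small. Then there is a Borel map $q:Z\to X$ with jumps $O(\tau/N)$ such that, for $t\le j<t'$,
\[
q_j=u_jh_js_jy_j,\qquad|u_j|=O(\tau\lambda^{t'-j}),\quad|h_j|=O(\tau),\quad|s_j|=O(\tau\lambda^{j-t}).
\]
\end{lem}

\begin{proof}
At a cut $t$ let $y^-$ be the end of the left segment and $y^+$ the start of the right one. Choose in a Borel way $u(t),h(t),s(t)$ of size $O(\tau)$ with $y^-=u(t)h(t)s(t)y^+$. Put
\[
u_j=\Phi^{j-t'}(u(t'))^{-1},\quad h_j=\Phi^{j-t}\exp\Big(\frac{t'-j}{t'-t}\log h(t)\Big),\quad s_j=\Phi^{j-t}s(t).
\]
Inside an interval the only jumps come from $h_j$, and they are $O(\tau/N)$. At a cut $t$, the formulas from the two sides both give points within $O(\tau\lambda^N)$ of $u(t)^{-1}y^-$.
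\end{proof}

\section{Embedding and universality}\label{sec:universality}

In this section we assume Theorem \ref{thm:spec}.

\subsection{Generalities}

Call a Borel system \emph{null} if it has no invariant probability measure. We use the following results of Hochman.

\begin{thm}\label{thm:hochman}
Let $Y$ be a mixing SFT of positive entropy, and let $t>0$.
\begin{enumerate}
\item $Y$ is $\ent(Y)$-universal \cite[Theorem 1.5]{Ho13}.
\item A free system whose ergodic measures all have entropy less than $t$ embeds on a full set in every $t$-universal system \cite[Corollary 4.3]{Ho13}.
\item Two free $t$-universal systems of entropy $t$, each having a unique measure of maximal entropy, which is Bernoulli, are isomorphic on full sets \cite[Proposition 1.4 and the proof of Theorem 1.7]{Ho13}.
\item Every null system embeds in $Y$ \cite[Theorem 1.1 and the remark after it]{Ho19}.
\end{enumerate}
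\end{thm}

\begin{lem}\label{lem:absorb}
Let $W$ be a Borel system in which every null system embeds. Then a system which embeds in $W$ on a full set embeds in $W$. If $W'$ is a second system in which every null system embeds, and $W,W'$ are isomorphic on full sets, then they are isomorphic.
\end{lem}

\begin{proof}
If $N$ is null then so is $N\times\mathbb N$, with the trivial action on $\mathbb N$. Hence $W$ contains infinitely many disjoint copies of $N$, and $W\sqcup N\cong W$. This gives the first claim. For the second, write $W\cong W_0\sqcup N$ and $W'\cong W_0\sqcup N'$ with $N,N'$ null. Both are isomorphic to $W_0\sqcup N\sqcup N'$.
\end{proof}

\subsection{Coding a shift of finite type}

The next argument uses separated sets and markers, as in \cite{QS,Bu}.

\begin{prop}\label{prop:sft}
For $0<t<\ent(X)$ there is a mixing SFT of entropy greater than $t$ whose free part embeds in $X$ with relatively compact image.
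\end{prop}

\begin{proof}
Fix an ergodic measure $\mu$ and a number $t'$ with $t<t'<\ent(\mu)$. Let $B_n(x,r)$ be the set of $y$ with $d(f^jx,f^jy)<r$ for $0\le j<n$. There is a $\tau>0$ such that, for large $n$,
\begin{equation}\label{eq:katok}
\text{a union of at most }e^{t'n}\text{ sets }B_n(x,3\tau)\text{ has measure less than }1/4.
\end{equation}
This half of Katok's entropy formula \cite{Ka} does not need compactness. Indeed, take a finite partition whose process has entropy greater than $t'$, and compact subsets of its atoms of total measure greater than $1-\theta$. Let $6\tau$ be less than the distances between these subsets. Most points spend all but $2\theta n$ of their first $n$ steps in them. The points of this kind in one set $B_n(x,3\tau)$ have at most $e^{\theta'n}$ names, where $\theta'\to0$ as $\theta\to0$. Now \eqref{eq:katok} follows from the Shannon--McMillan theorem.

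Choose a compact $Q$ with $\mu(Q)>0.9$, and let $M$ be given by Theorem \ref{thm:spec}. Fix a large $n_0\ge M$ and an orbit segment of length $10n_0$ which begins and ends in $Q$. Call it the \emph{marker}, and let $x_0$ be its first point. Put $W_r=\bigcup_{0\le j<9n_0}B_{n_0}(f^jx_0,r)$. By \eqref{eq:katok}, $\mu(W_{3\tau})<1/4$.

Let $\theta>0$ be small, $n$ large and $m=\lfloor\theta n\rfloor$. Call $x$ \emph{good} if $x,f^{n-1}x\in Q$ and the orbit of $x$ visits $W_{3\tau}$ fewer than $m/3$ times during each subinterval of $[0,n)$ of length $m$. By the ergodic theorem the good points have measure greater than $1/2$. Let $E$ be a maximal set of good points such that, for distinct $x,x'\in E$ and $|i|\le m$,
\begin{equation}\label{eq:separated}
d(f^{j+i}x,f^jx')\ge2\tau\quad\text{for some }j\text{ with }j,\,j+i\in[0,n).
\end{equation}
It is finite since $Q$ is compact. By maximality, the image of the good set under $f^m$ is covered by the sets $B_{n-2m}(f^{m+i}x,2\tau)$ with $x\in E$ and $|i|\le m$. So $(2m+1)|E|>e^{t'(n-2m)}$.

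Choose $\ell_1\in\{10m,10m+1\}$ with $n+\ell_1$ odd, and $\ell_2$ such that $\ell_2-\ell_1$ is a power of $2$ between $10m$ and $20m$. Let $Y$ be the SFT given by a graph with a central vertex and, for each $x\in E$, two loops of lengths $n+\ell_1$ and $n+\ell_2$. These lengths are coprime, so $Y$ is mixing. Its entropy is at least $(n+\ell_2)^{-1}\log|E|$, which exceeds $t$ for small $\theta$ and large $n$.

Define $p$ on the free part of $Y$ as follows.
\begin{itemize}
\item On the first $n$ steps of a loop belonging to $x$, called the \emph{data zone}, follow the orbit of $x$.
\item Fill the rest of the loop, called the \emph{marker zone}, alternately with gaps of length $n_0$ and copies of the marker. Begin with a gap, and end with a gap of length between $n_0$ and $12n_0$.
\end{itemize}
Theorem \ref{thm:spec} gives an equivariant Borel map $\varphi$ which is $\tau$-close to $p$ outside the gaps. Its image is bounded. We show that it is injective.

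Call a time $j$ \emph{loud} for $y$ if $f^i\varphi(y)\in W_{2\tau}$ for at least half of the $i\in[j,j+m)$. This depends only on $\varphi(y)$. Since $m$ is much larger than $n_0$, the time $j$ is loud if $[j,j+m)$ lies in a marker zone, and is not loud if it lies in a data zone.

Suppose $\varphi(y)=\varphi(y')$. If a loop of $y$ starts at time $j$, then $j-m$ is loud and $j$ is not. So a loop of $y'$ starts within $m$ of $j$, and symmetrically. This matches the loops of $y$ and $y'$ in order. Matched loops have lengths differing by at most $2m$, hence equal lengths. So the starting times for $y'$ are those for $y$ translated by a fixed $i$ with $|i|\le m$. By \eqref{eq:separated}, matched loops belong to the same point of $E$. Thus $y'$ is the translate of $y$ by $i$, and $\varphi(y)$ is fixed by $f^i$. There are runs longer than $m$ both of loud times and of times which are not loud, so $i=0$.
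\end{proof}

\subsection{Proofs of the embedding and isomorphism theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:sft} and Theorem \ref{thm:hochman}(1),(4), the system $X$ is $\ent(X)$-universal and contains every null system. It is exactly universal by Theorem \ref{thm:hochman}(2) and Lemma \ref{lem:absorb}. If $\ent(Z)<\ent(X)$, the same lemma embeds all of $Z$ in one of the SFTs of Proposition \ref{prop:sft}. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nil}]
By Parry's theorem \cite{Pa}, an automorphism of a compact nilmanifold is ergodic if and only if no eigenvalue on $\fg/[\fg,\fg]$ is a root of unity, and it is then mixing. Let $P$ be the minimal polynomial over $\mathbb Q$ of one of these eigenvalues, and let $\mathfrak n$ be the subalgebra generated by $\ker P(\Phi)$. It is rational and invariant. Brackets of eigenvectors are eigenvectors, so $\Phi|_{\mathfrak n}$ is diagonalizable over $\mathbb C$. Also $P(\Phi)$ annihilates $\mathfrak n/[\mathfrak n,\mathfrak n]$. Hence Theorem \ref{thm:main} applies to the corresponding subnilmanifold, and every null system embeds in $X$.

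It remains to show that $X$ is $\ent(X)$-universal. By \cite[Theorem 1.2]{Bu}, this holds for compact systems of finite entropy with almost weak specification. That property says that Lemma \ref{lem:connect}(2) holds when the gap before each segment of length $\ell$ is at least $M_\tau(\ell)=o(\ell)$. Here the norm of $\Phi^n|_{\fh}$ grows at most polynomially. By exponential mixing for H\"older functions \cite{GS}, the elements $g,g'$ in the proof of Lemma \ref{lem:connect} can be taken exponentially small in $n$, and then so are $u,h,s$. Consequently the same proof works with $M_\tau(\ell)=O_\tau(1+\log\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
All the systems listed are universal at their entropy and contain every null system. For the translations this follows from Theorem \ref{thm:main}, since they are mixing by Moore's theorem \cite{Mo}. For the symbolic systems see \cite{Ho13,Ho19}. By Theorem \ref{thm:hochman}(3) and Lemma \ref{lem:absorb}, it suffices to know that each has a unique measure of maximal entropy, and that this measure is Bernoulli.

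These facts are known. In the first two classes Haar measure has maximal entropy, and any measure of maximal entropy is invariant under $U$ and $S$; see \cite[Section 7]{EL} for translations and \cite{LY} for nilmanifolds. The group $G_0$ generated by $U$ and $S$ is closed, normal and unimodular. The set $G_0\Gamma$ is dense, by irreducibility in one case and ergodicity in the other. The lift of the measure to $G$ is right-invariant under $G_0$ and $\Gamma$, so it is Haar measure. Haar measure is Bernoulli by \cite{Da,Kan} and \cite{GS}, respectively.
\end{proof}

\section{Moves and kits}\label{sec:kits}

\subsection{Moves}

A \emph{move} at $x\in X$ is a triple $\alpha=(u,k,s)\in U\times H\times S$ with
\[
ux=ksx.
\]
We denote its components by $u_\alpha,k_\alpha,s_\alpha$. The orbit of $ux$ is a detour which leaves the orbit of $x$ and comes back displaced by $k$. Its distance from the orbit of $x$ satisfies
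\begin{equation}\label{eq:tails}
D_j(\alpha):=d(f^j(ux),f^jx)\le\min\{|\Phi^ju|,\ |k|+|\Phi^js|\}.
\end{equation}

Let $\Omega=X\times[0,\infty)^{\mathbb Z}$, with the metric $d(x,x')+\sum_j2^{-|j|}\min\{1,|\rho_j-\rho'_j|\}$ and the map $f\times\sigma$, where $\sigma$ is the left shift. In a pair $(x,\rho)\in\Omega$, we think of $\rho_j$ as the distance by which we may disturb the orbit at time $j$. The \emph{excess} of a move at $(x,\rho)$ is
\[
\ex(\alpha)=\max\Big\{|k|,\ \sup_j\,(D_j(\alpha)-\rho_j)\Big\}.
\]
Applying $\Phi$ to the components gives a move at $(fx,\sigma\rho)$ with the same excess.

Let $V_0=\fg/([\fg,\fg]+\fs+\fu)$, and let $\chi:G\to V_0$ be the corresponding homomorphism. It maps $H$ onto $V_0$. For a move $\alpha$ at $x$, the element $\gamma=s^{-1}k^{-1}u$ fixes $x$, so $\chi(k)=-\chi(\gamma)$ lies in $\chi(\Gamma)$. This abelian group is finitely generated, because lattices in connected Lie groups are \cite{GeS}. Its subgroups are then finitely generated as well, and we obtain:
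\begin{itemize}
\item[$(*)$] If the values $\chi(k_\alpha)$ of a family of moves are dense in a neighborhood of $0$, then finitely many of them generate a dense subgroup of $V_0$.
\end{itemize}

Moves persist under perturbation. For $g$ close to the identity, $g\gamma g^{-1}$ fixes $gx$ and has a factorization close to that of $\gamma$. This defines a move at $gx$, the \emph{continuation} of $\alpha$. It tends to $\alpha$ as $g$ tends to the identity, and has the same value of $\chi(k)$. By \eqref{eq:tails}, the excess is upper semicontinuous under continuation, as a function of the pair in $\Omega$.

\subsection{Kits}

Let $d_0$ be the ratio of the largest to the smallest of the numbers $|w|$ with $w\ne0$ and $\fg_w\neq0$. A finite subset of $U$ or $S$ is in \emph{general position} if no non-zero polynomial of degree at most $d_0$ on $\fu$ or $\fs$ vanishes on its logarithm. This condition is open and is preserved by invertible linear maps.

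By compactness we can fix $c_0>0$ and $0<\kappa<1/100$ with the following property. For every unit vector $v\in[\fh,\fh]$ there are $\xi,\xi'\in\fh$ of norm at most $1$ such that
\begin{equation}\label{eq:kappa}
\langle v,[\zeta,\zeta']\rangle\le-c_0\quad\text{for all }\zeta,\zeta'\in\fh\text{ with }\|\zeta-\xi\|,\ \|\zeta'-\xi'\|\le4\kappa.
\end{equation}

\begin{defn}
An \emph{$\varepsilon$-kit} at $(x,\rho)$ is a finite set of moves of excess less than $2\varepsilon$ such that:
\begin{itemize}
\item[(K1)] Every $h\in H$ with $|h|\le\varepsilon$ is at distance less than $\kappa\varepsilon$ from some $k_\alpha$.
\item[(K2)] The $u_\alpha$ are in general position, and so are the $s_\alpha$.
\item[(K3)] The $\chi(k_\alpha)$ generate a dense subgroup of $V_0$.
\end{itemize}
\end{defn}

Condition (K1) is what corrects drift. The other two allow us to pass to a finer scale. The set of pairs having an $\varepsilon$-kit is open and invariant in $\Omega$, and a kit remains one when $\rho$ is increased.

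\begin{lem}\label{lem:firstkit}
For every small $\varepsilon$ there is a pair $(x,\rho)$, with $\rho$ finitely supported, which has an $\varepsilon$-kit.
\end{lem}

\begin{proof}
Let $x$ be recurrent. Given $u_0\in U$, $s_0\in S$ and $k_0\in H$ with $|k_0|\le\varepsilon$, apply Lemma \ref{lem:connect}(1) to the points $u_0x$ and $\Phi^n(k_0)s_0f^nx$, where $n$ is large and $f^nx$ is near $x$. This gives a move $(u,k,s)$ at $x$ with $(u,k,\Phi^ns)$ as close as we like to $(u_0,k_0,s_0)$. One $n$ serves for finitely many triples, so we can arrange (K1) and (K2). By $(*)$ we can add finitely many moves to get (K3). All the moves can be taken with $|k|<2\varepsilon$, so by \eqref{eq:tails} a finitely supported $\rho$ makes their excess less than $2\varepsilon$.
\end{proof}

\subsection{Passing to a finer scale}

\begin{prop}\label{prop:refine}
For every $c>0$ there is a $C>0$ such that the following holds for all sufficiently small $\varepsilon$. Let $\cX\subseteq\Omega$ be compact and invariant. Suppose that every orbit in $\cX$ contains a pair $(hy,\rho)$, where $|h|\le c\varepsilon$ and $(y,\rho)$ has an $\varepsilon$-kit. Then $(x,\rho+C\varepsilon)$ has an $\varepsilon/2$-kit for every $(x,\rho)\in\cX$.
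\end{prop}

\begin{proof}
In this proof implicit constants may depend on $c$. The pairs in $\cX$ for which the conclusion fails form a closed invariant set. So it is enough to prove the conclusion for one pair in each minimal subset of $\cX$.

In a given minimal set, choose $(x,\rho)=(hy,\rho)$ as in the hypothesis. Conjugating the kit at $(y,\rho)$ by $h$ gives a finite set $\mathcal M$ of moves at $(x,\rho)$. Conjugation increases $D_j$ by at most $2|h|$ and moves each $k_\alpha$ by $O(\varepsilon^2)$. Hence $\mathcal M$ satisfies (K2), (K3), and (K1) with $2\kappa$ in place of $\kappa$. Its moves have excess less than some $r_1$ with $2\varepsilon\le r_1=O(\varepsilon)$. Put $F=\{k_\alpha:\alpha\in\mathcal M\}$.

Every point in the product of a minimal system and a compact group rotation is recurrent. So there is a sequence of times $n\to\infty$ along which
\[
(f^nx,\sigma^n\rho)\to(x,\rho)\qquad\text{and}\qquad\Phi^n|_{\fh}\to\mathrm{id}.
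\]
All limits below are taken along this sequence, and $m=\lfloor n/2\rfloor$.

\medskip
\emph{Step 1: Concatenation.} Let $\alpha=(u,k,s)$ and $\beta$ be moves at $(x,\rho)$ of small excess. Let $\beta_n$ be the continuation of $\beta$ to $f^nx$. Then $\Phi^{-n}\beta_n=(u',k',s')$ is a move at $x$ of excess at most $\ex(\beta)+o(1)$. Both $\Phi^ms$ and $\Phi^mu'$ tend to the identity. Factoring $\Phi^m(u's^{-1})$ and applying $\Phi^{-m}$, we get
\begin{equation}\label{eq:refactor}
u's^{-1}=\tilde s^{-1}\tilde h^{-1}\tilde u,
\end{equation}
where $\Phi^m\tilde s$, $\tilde h$ and $\Phi^m\tilde u$ tend to the identity. The product $(s'^{-1}k'^{-1}u')(s^{-1}k^{-1}u)$ fixes $x$. Substituting \eqref{eq:refactor} into it shows that
\[
\alpha*_n\beta=(u'',k'',s''):=\big((k\tilde uk^{-1})u,\ k\tilde hk',\ (k'^{-1}\tilde sk')s'\big)
\]
is a move at $x$. We have
\begin{equation}\label{eq:limits}
u''\to u_\alpha,\qquad k''\to k_\alpha k_\beta,\qquad\Phi^ns''\to s_\beta.
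\end{equation}
Moreover $u''x=(k\tilde uk^{-1})ux=k\tilde h\tilde s\,u'x$. Using the first expression for times $j\le m$ and the second for $j\ge m$ gives
\begin{equation}\label{eq:excess}
\limsup\ex(\alpha*_n\beta)\le\max\{\ex(\alpha),\ |k_\alpha|+\ex(\beta)\}.
\end{equation}

Let $\cK(r)\subseteq H$ be the closure of the set of $k_\alpha$, as $\alpha$ ranges over the moves at $(x,\rho)$ of excess less than $r$. From \eqref{eq:limits}, \eqref{eq:excess} and induction we obtain, for small $r,r'$:
\begin{itemize}
\item[$(**)$] If a word of any length has letters in $\cK(r)$, and all its partial products have size less than $r'$, then its product lies in $\cK(r+r')$.
\end{itemize}

\medskip
\emph{Step 2: Inverses.} We claim that $\cK(2r_1)^{-1}\subseteq\cK(r_2)$ for some $r_2$ with $2r_1\le r_2=O(\varepsilon)$.

By (K1), for every small $h$ there is a $k_1\in F$ with $|hk_1|\le\max\{|h|-\varepsilon/2,\varepsilon/2\}$. Given $k\in\cK(2r_1)$, form an infinite word as follows. If the current product has size at most $\varepsilon/2$, append $k$. Otherwise append such a $k_1$. Then $k$ is appended infinitely often, and all partial products have size $O(\varepsilon)$. By compactness, the partial products $g,g'$ just before two of these occurrences of $k$ can be taken arbitrarily close. The subword strictly between them has product $(gk)^{-1}g'$, which is close to $k^{-1}$. Its partial products have size $O(\varepsilon)$, so the claim follows from $(**)$.

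\medskip
\emph{Step 3: The abelianization.} Let $V=\fh/[\fh,\fh]$, and for small $h$ let $\pi(h)\in V$ be the class of $\log h$. The map $\pi$ is additive on products of small elements. We claim that $\pi(\cK(2r_1))$ generates a dense subgroup of $V$.

If not, there is a non-zero linear functional $\ell$ on $V$ taking integer values on $\pi(\cK(2r_1))$. Regard $\ell$ as a functional on $\fg$ which vanishes on $\fs+[\fh,\fh]+\fu$. If it also vanished on $[\fs,\fu]$, it would vanish on $[\fg,\fg]$ and define a non-zero functional on $V_0$, contrary to (K3). So $\ell$ does not vanish on $[\fs,\fu]$.

Let $\alpha,\beta\in\mathcal M$. For large $n$ the moves $\alpha$, $\Phi^{-n}\beta_n$ and $\alpha*_n\beta$ have excess less than $2r_1$. Hence $\ell\pi(\tilde h)=\ell\pi(k'')-\ell\pi(k)-\ell\pi(k')$ is an integer. It tends to zero, so
\begin{equation}\label{eq:vanish}
\ell\pi(\tilde h)=0\quad\text{for all }\alpha,\beta\in\mathcal M\text{ and all large }n.
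\end{equation}
We contradict this by finding the leading term of $\ell\pi(\tilde h)$.

For small $\xi\in\fs$ and $\zeta\in\fu$, write $\exp(\zeta)\exp(\xi)^{-1}=s_1^{-1}h_1^{-1}u_1$ and put $\Theta(\xi,\zeta)=\pi(h_1)$. The function $\Theta$ is analytic and satisfies $\Theta(\Phi\xi,\Phi\zeta)=\Phi\Theta(\xi,\zeta)$. By the Baker--Campbell--Hausdorff formula, the bilinear term of $\ell\Theta$ is $\ell([\zeta,\xi])$, which is not identically zero.

Give linear coordinates on $\fg_w$ the weight $|w|$. On polynomials of weight $w$ in $\xi$ and $w'$ in $\zeta$, composition with $\Phi$ has only eigenvalues of modulus $e^{w'-w}$. Since $\Phi$ is an isometry of $V$, only terms with $w=w'$ occur in the Taylor series of $\Theta$. Thus $\Theta=\sum_w\Theta_w$, where $\Theta_w$ is a $\Phi$-equivariant polynomial of weight $w$ in each variable, and $w$ ranges over a discrete set. Let $w_0$ be the least weight with $\ell\Theta_{w_0}\ne0$. The bilinear term shows that $w_0$ is at most the largest weight of a coordinate. So $\Theta_{w_0}$ has degree at most $d_0$ in each variable.

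By (K2) we can fix $\alpha\in\mathcal M$ so that, with $\xi=\log s_\alpha$, the polynomial $P=\ell\Theta_{w_0}(\xi,\cdot)$ is non-zero. For $\beta\in\mathcal M$ let $\zeta_{\beta,n}=\log u_{\beta_n}$, which tends to $\log u_\beta$. Then
\[
\pi(\tilde h)=\Phi^{-m}\Theta(\Phi^m\xi,\Phi^{m-n}\zeta_{\beta,n}).
\]
The coordinates of weight $w$ of the two arguments are bounded by $e^{-wm+o(n)}$ and $e^{-w(n-m)+o(n)}$. By absolute convergence of the Taylor series, the terms of weight greater than $w_0$ contribute $O(e^{-w_1n})$ for some $w_1>w_0$. Using equivariance for the other terms, we get
\[
\ell\pi(\tilde h)=P(\Phi^{-n}\zeta_{\beta,n})+O(e^{-w_1n}),
\]
with a constant independent of $n$. Since $P$ has weight $w_0$, the polynomial $P\circ\Phi^{-n}$ has norm $e^{-w_0n+o(n)}$. By (K2), for large $n$ the largest absolute value of a polynomial of degree at most $d_0$ at the points $\zeta_{\beta,n}$ is at least a fixed positive multiple of its norm. So for every large $n$ there is a $\beta\in\mathcal M$ with $\ell\pi(\tilde h)\neq0$. This contradicts \eqref{eq:vanish} and proves the claim.

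\medskip
\emph{Step 4: Commutators.} We claim that there is an $r_3=O(\varepsilon)$ with the following property. For every $h$ with $|h|\le2r_1$ there are elements $k\in\cK(r_3)$ with $d(k,h)=O(\varepsilon^2)$ and with $\pi(k)$ arbitrarily close to $\pi(h)$.

First let $g\in H$ have size $O(\varepsilon)$, with $\pi(g)=0$ and $\log g\ne0$. Apply \eqref{eq:kappa} to $v=\log g/\|\log g\|$, and choose $k_1,k_2\in F$ within $2\kappa\varepsilon$ of $\exp(\varepsilon\xi)$ and $\exp(\varepsilon\xi')$. Their commutator $k_3=k_1k_2k_1^{-1}k_2^{-1}$ satisfies
\[
\pi(k_3)=0,\qquad|k_3|=O(\varepsilon^2),\qquad\langle v,\log k_3\rangle\le-c_0\varepsilon^2+O(\varepsilon^3).
\]
Also $\log(gk_3)=\log g+\log k_3+O(\varepsilon^3)$. Hence $\|\log(gk_3)\|\le\|\log g\|-c_0\varepsilon^2/2$, provided that $\|\log g\|$ exceeds a suitable constant times $\varepsilon^2$.

Now suppose that $k,h'$ have size $O(\varepsilon)$ and $\pi(k)=\pi(h')$. Apply the preceding paragraph repeatedly, starting from $g=h'^{-1}k$. In this way we multiply $k$ on the right by letters of $F\cup F^{-1}$ until it is within $O(\varepsilon^2)$ of $h'$. All partial products have size $O(\varepsilon)$, and the final value of $\pi$ is unchanged. Call this a \emph{correction towards $h'$}.

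By Step 3, $\pi(h)$ is arbitrarily close to a finite sum $\sum\pi(k_i)$ with $k_i\in\cK(2r_1)^{\pm1}$. The Steinitz lemma \cite{GrS} says that vectors of norm at most $r$, whose sum has norm $O(r)$, can be ordered so that all partial sums have norm $O(r)$. Order the $k_i$ in this way, and let $v_i=O(\varepsilon)$ be the partial sums. Fix a linear section $\iota:V\to\fh$. Multiply by the $k_i$ in turn, and after the $i$-th make a correction towards $\exp\iota(v_i)$. At the end make a correction towards $h\exp\iota(\sum\pi(k_i)-\pi(h))$. By Step 2 all letters used lie in $\cK(r_2)$. The partial products have size $O(\varepsilon)$, with a constant independent of the length of the word. The claim follows from $(**)$.

\medskip
\emph{Step 5: The new kit.} Apply Step 4 to all $h$ with $|h|\le\varepsilon/2$. We obtain moves of excess less than $r_3$ with $|k|<\varepsilon$. Since $O(\varepsilon^2)<\kappa\varepsilon/2$, finitely many of them satisfy (K1) at scale $\varepsilon/2$. Near the identity $\chi|_H$ factors through $\pi$, so their values $\chi(k)$ are dense in a neighborhood of $0$. By $(*)$, finitely many of them satisfy (K3).

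For each $\alpha\in\mathcal M$, Step 4 also gives a move $\beta(\alpha)$ of excess less than $r_3$ whose central component is within $O(\varepsilon^2)$ of $k_\alpha^{-2}$. Consider the moves
\[
\alpha*_{n'}(\beta(\alpha)*_n\alpha),\qquad\alpha\in\mathcal M,
\]
where $n$ is large, $n'$ is much larger, and both are independent of $\alpha$. By \eqref{eq:limits} and \eqref{eq:excess}, such a move $(u,k,s)$ has excess $O(\varepsilon)$ and $|k|<\varepsilon$, while $u$ is close to $u_\alpha$ and $\Phi^{n+n'}s$ is close to $s_\alpha$. So these moves satisfy (K2).

All the moves chosen have $|k|<\varepsilon$ and excess at most $C\varepsilon$ at $(x,\rho)$, for a constant $C$. Their excess at $(x,\rho+C\varepsilon)$ is therefore less than $\varepsilon$, and together they form an $\varepsilon/2$-kit.
\end{proof}

\section{Equivariant shadowing}\label{sec:shadowing}

\subsection{Assumptions}

Fix a free Borel system $(Z,T)$. A \emph{reservoir of scale $\varepsilon$} is a compact invariant set $\cY\subseteq\Omega$ in which every pair has an $\varepsilon$-kit. Let $q:Z\to X$ and $\rho:Z\to[0,\infty)$ be Borel, and let $0<\delta<1$. We say that $(q,\rho)$ is \emph{$\delta$-close} to $\cY$ if the jumps of $q$ are at most $\delta$, and the pair $\big(q(z),(\rho(T^jz))_j\big)$ is within $\delta$ of $\cY$ for every $z$. In this case $q$ and $\rho$ are bounded.

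\subsection{The inductive step}

\begin{prop}\label{prop:step}
For every reservoir $\cY$ of small scale $\varepsilon$ there is a $\delta>0$ with the following property. If $(q,\rho)$ is $\delta$-close to $\cY$, then there are a reservoir $\cY'$ of scale $\varepsilon/2$ and a Borel function $\rho':Z\to[0,\infty)$ such that, for every $\delta'>0$, some pair $(q',\rho')$ is $\delta'$-close to $\cY'$ and satisfies
\begin{equation}\label{eq:budget}
d(q'(z),q(z))+\rho'(z)\le\rho(z)+O(\varepsilon)\qquad\text{for all }z\in Z.
\end{equation}
\end{prop}

\begin{proof}
By compactness and continuation there are $\eta>0$ and $R$ such that every pair within $3\eta$ of $\cY$ has an $\varepsilon$-kit whose moves satisfy $|u|,|s|\le R$. We choose a large integer $L$ and then a very small $\delta$. We write $o(1)$ for quantities which these choices make uniformly as small as we wish.

Cut the orbits of $Z$ into blocks $[a,b]$ with $4L\le b-a\le8L$, consecutive blocks sharing an endpoint.
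\begin{itemize}
\item Let $A\subseteq Z$ consist of the times $a<j<a+2L$ in each block. On $A$ we shall spend $\rho$, and elsewhere we keep it.
\item Call the time $a+3L$ \emph{marked}. No time within $L$ of it lies in $A$.
\end{itemize}

\emph{Correcting the drift.} Consider a block, and a kit as above at $(q_{a+L},\sigma^{a+L}\rho)$. A move $(u,k,s)$ of this kit gives the orbit segment $y^*_j=f^{j-a-L}(uq_{a+L})$, $a\le j\le b$. On the block, $q$ is within $o(1)$ of the orbit of $q_{a+L}$. Therefore
\begin{align*}
d(y^*_a,q_a)&=o(1),\\
d(y^*_j,q_j)&\le\rho_j+3\varepsilon&&(a<j<a+2L),\\
d(y^*_j,\Phi^{j-a-L}(k)q_j)&=o(1)&&(a+2L\le j\le b).
\end{align*}

Suppose that we arrive at time $a$ at a point $gq_a$ with $|g|\le\varepsilon/4$. Write $g=u_0h_0s_0$, so that $|h_0|\le\varepsilon/2$. By (K1), choose the move so that $k$ is within $\kappa\varepsilon$ of $\Phi^L(h_0)^{-1}$. We have $gq_a=u_1h_1s_1y^*_a$, where the factors have size $O(\varepsilon)$ and $d(h_1,h_0)=o(1)$. Jump along $U$ to $h_1s_1y^*_a$, and follow its orbit $\Phi^{j-a}(h_1s_1)y^*_j$ through the block. At time $b$ we are within $2\kappa\varepsilon+o(1)<\varepsilon/4$ of $q_b$, so the procedure can be repeated in the next block.

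Do this along any finite run of consecutive blocks, starting at the value of $q$, and then remove the jumps by Lemma \ref{lem:unstable}. Marked times are at distance at least $L$ from the ends of the blocks, so the stable and unstable corrections are $o(1)$ there. We obtain an orbit segment $(y_j)$ over the run such that
\begin{align}
d(y_j,q_j)&\le\rho_j1_A(j)+O(\varepsilon)\quad\text{for all }j,\label{eq:tube1}\\
d(y_j,hq_j)&=o(1)\quad\text{for some }h\text{ of size }O(\varepsilon),\text{ if }j\text{ is marked}.\label{eq:tube2}
\end{align}

\emph{The map $q'$.} Group the blocks in a Borel way into runs of length at least $N$, and choose such a segment over each run. To make the choice Borel, relax the bounds to slightly weaker strict inequalities, and take the first suitable initial point in a fixed dense sequence of $X$. The ends of the runs are not in $A$, so adjacent segments are $O(\varepsilon)$-close there.

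Lemma \ref{lem:glue} now gives a Borel map $q'$ with jumps $O(\varepsilon/N)$, and $y_j=q'_j$ still satisfies \eqref{eq:tube1} and \eqref{eq:tube2}.  Explicitly, there is a constant $c=O(1)$ such that, for every $N$,
\begin{equation}\label{eq:tube}
\begin{aligned}
d(y_j,q_j)&\le\rho_j1_A(j)+c\varepsilon\quad\text{for all }j,\\
d(y_j,hq_j)&\le\eta/2\quad\text{for some }h\text{ with }|h|\le c\varepsilon,\text{ if }j\text{ is marked}.
\end{aligned}
\end{equation}

\emph{The new reservoir.} For $z\in Z$, let $\omega(z)$ be the sequence which records $q$, $\rho$ and the blocks along the orbit of $z$. The closure $\Sigma$ of the set of these sequences is compact and shift-invariant. Let $\mathcal T$ be the set of $(x,\omega)\in X\times\Sigma$ such that $y_j=f^jx$ satisfies \eqref{eq:tube} for the data recorded in $\omega$. It is compact, invariant, and independent of $N$. Let $\cX\subseteq\Omega$ be its image under $(x,\omega)\mapsto(x,(1-1_A)\rho)$.

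Let $(x,\omega)\in\mathcal T$, let $j$ be marked, and let $h$ be as in \eqref{eq:tube}. Then $d(h^{-1}f^jx,q_j)\le\eta$, and $(1-1_A)\rho$ agrees with $\rho$ within distance $L$ of $j$. So the pair
\[
\big(h^{-1}f^jx,\ \sigma^j((1-1_A)\rho)\big)
\]
is within $3\eta$ of $\cY$, and has an $\varepsilon$-kit. Thus Proposition \ref{prop:refine} applies to $\cX$. Adding $C\varepsilon$ to the second coordinate turns $\cX$ into a reservoir $\cY'$ of scale $\varepsilon/2$. Put
\[
\rho'=(1-1_A)\rho+C\varepsilon.
\]
Then \eqref{eq:budget} follows from the first line of \eqref{eq:tube}.

Finally, as $N\to\infty$ the pairs $(q'(z),\omega(z))$, $z\in Z$, remain in a fixed compact set. All their limit points lie in $\mathcal T$, because the jumps tend to zero and the conditions \eqref{eq:tube} are closed. So $(q',\rho')$ is $\delta'$-close to $\cY'$ for large $N$.
\end{proof}

\subsection{Convergence}

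\begin{cor}\label{cor:shadow}
For every reservoir $\cY$ of small scale $\varepsilon$ there is a $\delta>0$ such that, if $(q,\rho)$ is $\delta$-close to $\cY$, then there is an equivariant Borel map $\varphi:Z\to X$ with $d(\varphi(z),q(z))\le\rho(z)+O(\varepsilon)$ for all $z$.
\end{cor}

\begin{proof}
Iterate Proposition \ref{prop:step}, starting from $(q^{(0)},\rho^{(0)})=(q,\rho)$. At each stage the new reservoir is determined before $\delta'$ is chosen, so we can take $\delta'$ small enough for the next stage. We obtain pairs $(q^{(n)},\rho^{(n)})$ whose jumps tend to zero, and
\[
d(q^{(n+1)}(z),q^{(n)}(z))\le\rho^{(n)}(z)-\rho^{(n+1)}(z)+O(2^{-n}\varepsilon).
\]
For every $z$, the sum of these distances is at most $\rho(z)+O(\varepsilon)$. So $q^{(n)}$ converges at every point of $Z$. The limit is Borel and has no jumps, that is, it is equivariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
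Choose $\varepsilon$ so small that the term $O(\varepsilon)$ in Corollary \ref{cor:shadow} is less than $\tau/2$. By Lemma \ref{lem:firstkit} there is a pair $(x^*,\rho^*)$ with an $\varepsilon$-kit, where $\rho^*$ is supported in some interval $[-W,W]$. Choose a small $\eta<\tau/2$ such that $(x,\rho^*)$ has an $\varepsilon$-kit whenever $d(x,x^*)\le\eta$. Let $M_0$ be given by Lemma \ref{lem:connect} for $Q\cup\{x^*\}$ and a sufficiently small constant multiple of $\eta$. Put $M=2(M_0+W)+3$.

Let $Z$, $B$ and $p$ be given. Mark the middle time, rounded down, of each run outside $B$. Extend $p$ by giving it the value $x^*$ at the marked times. Let $\rho:Z\to[0,\infty)$ be a copy of $\rho^*$ around each marked time, and zero elsewhere. Then $\rho$ vanishes on $B$.

Cut the orbits at marked times into intervals of length at least $N$. On each, choose an orbit segment close to $p$ by Lemma \ref{lem:connect}(2), making the choice Borel as before. Lemma \ref{lem:glue} gives a Borel map $q:Z\to X$ with jumps $O(1/N)$, which is within $\eta$ of $p$ wherever $p$ is defined.

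Take the closure of the set of sequences recording $p$, $\rho$ and the marks along orbits of $Z$. Let $\cY$ consist of the pairs $(x,(\rho_j))$ such that, for some sequence in this closure with the given $(\rho_j)$, we have $d(f^jx,p_j)\le\eta$ wherever $p_j$ is defined. Since the runs have bounded length, $\cY$ is compact and invariant. Every orbit in $\cY$ has an $\varepsilon$-kit at its marked times, hence at all times. So $\cY$ is a reservoir of scale $\varepsilon$, and it does not depend on $N$.

As at the end of the proof of Proposition \ref{prop:step}, the pair $(q,\rho)$ is as close to $\cY$ as we like when $N$ is large. Corollary \ref{cor:shadow} gives an equivariant Borel map $\varphi$, and $d(\varphi(z),p(z))<\tau/2+\eta<\tau$ for $z\in B$.
\end{proof}

\end{document}
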